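\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\def\p{\partial}
\def\R{\mathbb{R}}
\def\Riem{\mathcal{R}\mathrm{iem}}
\def\HP{\mathbb{H}P}
\def\CP{\mathbb{C}P}

\begin{document}
\title{Concordance and isotopy of metrics of positive scalar curvature: products and surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Walsh proved that the ends of a Gromov-Lawson concordance on a closed simply connected manifold of dimension at least five are isotopic. We obtain isotopies from \emph{arbitrary} concordances in two situations. First, concordant metrics on any closed manifold become isotopic after taking the product with any closed manifold of dimension at least three, such as a flat $3$-torus. Second, on a simply connected manifold of dimension at least five, concordant metrics are isotopic as soon as they are related by Gromov-Lawson surgeries along some oriented cobordism. We also prove Walsh's theorem for all fundamental groups in all dimensions at least five, with inverse surgeries allowed. The general concordance-isotopy problem is not settled here.
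\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
For a closed manifold $X$ of dimension $n$, let $\Riem^+(X)$ be its space of metrics of positive scalar curvature (\emph{psc-metrics}). Two psc-metrics $g_0,g_1$ are \emph{isotopic} if a path in this space joins them. They are \emph{concordant} if $X\times I$ has a psc-metric equal to $g_i+dt^2$ near $X\times\{i\}$. Traversing an isotopy slowly produces a concordance. The converse fails when $n=4$, by work of Ruberman \cite{Ru}. For $n\geq5$ it is a long-standing problem, whose consequences are described in \cite[\S9]{ERW}. A solution was announced in \cite{Bo}, but later work such as \cite{EW} treats the problem as open, and we do not use that announcement.

Walsh \cite{W1} studied concordances built by surgery. A Morse function on a cobordism $\{W^{n+1};X_0,X_1\}$ is \emph{admissible} if all its indices are at most $n-2$. Applying the construction of \cite{GL,Ga} at each critical point extends a psc-metric $g_0$ on $X_0$ over $W$, and yields a psc-metric $g_1$ on $X_1$. The extension is a \emph{Gromov-Lawson cobordism}, or a \emph{Gromov-Lawson concordance} if $W=X\times I$. The main theorem of \cite{W1}, Theorem 1.5, says that the ends of a Gromov-Lawson concordance are isotopic if $X$ is simply connected and $n\geq5$. Frenck \cite{Fr}, building on \cite{W2}, showed for $n\geq6$ that the isotopy class of $g_1$ depends only on $g_0$ and on a suitable bordism class of $W$. This removes the hypothesis on $\pi_1(X)$ when $n\geq 6$. In these results the concordance is of a special kind.

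\subsection{Main results}
Our first theorem makes no assumption on the manifold, the metrics or the concordance.

\begin{Theorem}\label{product}
Let $g_0$ and $g_1$ be concordant psc-metrics on a closed manifold $X$. Let $Y$ be a closed manifold with $\dim Y\geq3$, and let $g_Y$ be any metric on $Y$ for which $g_0+g_Y$ and $g_1+g_Y$ have positive scalar curvature. Then $g_0+g_Y$ and $g_1+g_Y$ are isotopic in $\Riem^+(X\times Y)$.
\end{Theorem}

The interesting case is when $Y$ has no psc-metric, as for a flat torus or a Ricci-flat Bott manifold (a spin $8$-manifold with $\hat A=1$). Such products do not simply merge all components. For instance, the infinitely many classes on $S^{4j-1}$, $j\geq 2$, of \cite{Ca} stay distinct after multiplying by a Bott manifold, because $\hat A$ is multiplicative. Theorem \ref{product} immediately solves the stable form of the problem.

\begin{Corollary}
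Let $(Y,g_Y)$ be closed and scalar-flat with $\dim Y\geq3$. In the direct limit over the manifolds $X\times Y^j$, isotopy classes and concordance classes of psc-metrics coincide.
\end{Corollary}

The remaining results concern $X$ itself. In a \emph{two-sided} Gromov-Lawson cobordism (Definition \ref{twosided}) critical points of all indices may occur, in any order. Each is crossed by a Gromov-Lawson surgery performed either upwards or downwards.

\begin{Theorem}\label{glconc}
Let $X$ be any closed manifold of dimension $n\geq5$. The ends of a two-sided Gromov-Lawson concordance on $X\times I$ are isotopic.
\end{Theorem}

The bound on $n$ cannot be lowered to $4$. Ruberman's non-isotopic metrics have the form $g$ and $\phi^*g$ with $\phi$ pseudo-isotopic to the identity, so they are the ends of a Gromov-Lawson concordance without critical points.

In the simply connected case we can separate the surgeries from the concordance. If $W$ is a cobordism from $X$ to itself, let $\widehat W$ be the closed manifold obtained by gluing its ends together. Let $\alpha:\Omega^{Spin}_*\to KO_*$ be the index of the Dirac operator.

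\begin{Theorem}\label{cobordant}
Let $X$ be a closed, oriented, simply connected manifold of dimension $n\geq5$. Let $W$ be an oriented cobordism from $X$ to itself carrying a two-sided Gromov-Lawson cobordism from $g_0$ to $g_1$.
\begin{enumerate}
\item[(a)] If $X$ is not spin, then $g_0$ and $g_1$ are isotopic.
\item[(b)] If $W$ is spin, the following are equivalent: $g_0$ and $g_1$ are isotopic; $g_0$ and $g_1$ are concordant; $\alpha(\widehat W)=0$.
\end{enumerate}
\end{Theorem}

If the Morse function is admissible, then $W$ is $2$-connected relative to its upper end, so $W$ is spin whenever $X$ is. Thus, \emph{for metrics on $X$ related by an oriented Gromov-Lawson cobordism, every concordance implies isotopy}. Walsh's theorem is the case in which $W=X\times I$ and the concordance is the Gromov-Lawson cobordism itself.

\begin{Corollary}\label{diffeo}
Let $X$ be as in Theorem \ref{cobordant} and let $g\in\Riem^+(X)$.
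\begin{enumerate}
\item[(a)] For an orientation-preserving diffeomorphism $\phi$, the metrics $g$ and $\phi^*g$ are isotopic if and only if they are concordant. This always happens if $X$ is not spin. If $X$ is spin, it happens exactly when $\alpha$ vanishes on the mapping torus of $\phi$.
\item[(b)] If $X$ is spin, $\alpha(\widehat W)$ gives a bijection from the set of isotopy classes reached from $g$ by oriented Gromov-Lawson cobordisms onto $KO_{n+1}$.
\end{enumerate}
\end{Corollary}

\subsection{The connection with earlier work and with the general problem}
All of these results rest on Theorem \ref{circle}, an existence and uniqueness theorem for psc-metrics with a rotational symmetry and a prescribed boundary. On closed manifolds, existence is due to Wiemeler \cite{Wi}, and B\"ar and Hanke \cite{BH} proved that the space of such metrics is contractible. We need the version relative to a boundary and give a direct proof. One step adapts Gromov's device of compressing an open manifold into a thin subset.

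The use of Cerf theory in section \ref{twosidedsec} follows \cite{W2,Fr}. What Theorem \ref{glconc} adds to \cite{Fr} is the dimension $n=5$ and the inverse surgeries. Proposition \ref{bordism} is modelled on Frenck's bordism invariance theorem. The spin case of Corollary \ref{diffeo}(a) is proved in \cite{Fr} for $n=6,7$. The splitting of $\HP^2$-bundles in Lemma \ref{hp} is due to Korda\ss{} \cite{Ko} and Ebert and Wiemeler \cite{EW}, who used it to compare spaces of psc-metrics on different manifolds. Lemma \ref{bundle} also covers $\CP^2\times\CP^2$, the case which the method of \cite{EW} does not reach.

The statement one would most like is Theorem \ref{product} with $Y$ a point and $n\geq5$. We neither prove nor disprove it. We also leave open Theorem \ref{product} for $\dim Y=1,2$, and the analogue of Theorem \ref{cobordant} for general fundamental groups.

\section{Definitions and preliminary results}

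\subsection{Isotopy relative to the boundary}
We write $R_g$ for scalar curvature and $[g]$ for the isotopy class of $g$. The empty manifold has one class, written $\emptyset$. Metrics on a compact manifold $M$ are taken to be products near $\p M$, so they extend cylindrically to $M_\infty=M\cup(\p M\times[0,\infty))$. Two psc-metrics on $M$ are \emph{isotopic relative to the boundary} if their extensions are joined by a path of psc-metrics which is constant outside a compact set.

Inserting a cylinder along a hypersurface near which a metric is a product does not alter its isotopy class. So the class of a closed psc-manifold is unchanged when a piece is modified by an isotopy relative to the boundary.

\subsection{The surgery map}
Let $ds^2_{q-1}$ be the unit round metric. Let $g^q_{tor}$ be a torpedo metric on $D^q$ with boundary $ds_{q-1}^2$, as in \cite[\S2.3]{W1}; it is $O(q)$-invariant, and psc if $q\geq3$. We use Chernysh's refinement of the Surgery Theorem.

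\begin{Theorem}[\cite{Ch,EF}]\label{chernysh}
Let $K$ be closed, $q\geq3$, and let $g_K+g^q_{tor}$ be psc. For a codimension zero embedding $\varphi:K\times D^q\to M$, the inclusion into $\Riem^+(M)$ of the subspace of metrics with $\varphi^*g=g_K+g_{tor}^q$ is a weak homotopy equivalence. The same holds with a fixed boundary metric, if $\varphi$ maps into the interior of $M$.
\end{Theorem}

Let $M_\varphi$ be the result of surgery on $\varphi:S^{k-1}\times D^q\to M$, with $q\geq3$. Represent a class by a metric equal to $ds_{k-1}^2+g^q_{tor}$ on the image of $\varphi$, and replace this piece by $g^k_{tor}+ds^2_{q-1}$. When $k=0$ this adds a round sphere. By Theorem \ref{chernysh} we get a well-defined map
\[
S_\varphi:\pi_0\Riem^+(M)\longrightarrow\pi_0\Riem^+(M_\varphi),
\]
which is the effect of the Gromov-Lawson construction on isotopy classes. The following properties are immediate from the definition and Theorem \ref{chernysh}.
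\begin{enumerate}
\item[(S1)] $S_\varphi$ is natural under diffeomorphisms, and unchanged by isotopies of $\varphi$ and by the action of $O(k)\times O(q)$.
\item[(S2)] The maps associated to disjoint embeddings commute.
\item[(S3)] If also $k\geq3$, then $S_\varphi$ is bijective, with inverse given by the reverse surgery.
\end{enumerate}

\subsection{Connection metrics}\label{connection}
Consider a bundle over a compact base whose structure group acts isometrically on a compact psc fibre $(F,g_F)$. A base metric $g_B$ and a connection give a metric on the total space with fibres $\delta^2g_F$. Its scalar curvature is $R_{g_B}+\delta^{-2}R_{g_F}-\delta^2|A|^2$, where $A$ is O'Neill's tensor \cite[Chapter 9]{Be}. This is positive for small $\delta$. Base metrics and connections form convex sets, so the resulting isotopy class does not depend on them.

\section{Metrics with a rotational symmetry}

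Call a compact $O(2)$-manifold $M$ \emph{rotational} if no component is fixed pointwise and $M$ is an invariant submanifold of some $Q\times\R^2$. Here $O(2)$ acts trivially on the manifold $Q$ and in the standard way on $\R^2$. The fixed set, of codimension two, is the \emph{axis}. Collars are chosen equivariantly.

\begin{Theorem}\label{circle}
Let $M$ be a rotational manifold, each of whose components meets the axis. Let $b$ be an invariant psc-metric on $\p M$. Then $b$ extends to an invariant psc-metric on $M$, and any two such extensions are isotopic relative to the boundary.
\end{Theorem}

\subsection{Reduction to a linear problem}
We work on $M_\infty$, with axis $Z$ and with coordinate $t$ on the ends. Let $L$ be the hypersurface where the $\R^2$-coordinate lies in $\R\times0$, and let $N\subset L$ be the half where it lies in $[0,\infty)\times 0$. Thus $N$ is the orbit space and $\p N=Z$. Rotation by $\pi$ restricts to a reflection $\sigma$ of $L$ in $Z$. The words \emph{even} and \emph{odd} refer to $\sigma$. An odd function is \emph{positive} if it is positive on $N\setminus Z$ and its differential is nowhere zero on $Z$. The quotient of an odd function by a positive one is smooth.

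Invariant metrics on $M_\infty$ are exactly the warped products $h+f^2d\theta^2$, where $h$ is an even metric on $L$, the function $f$ is odd and positive, and $|df|_h=1$ on $Z$. The last condition says that the cone angle is $2\pi$. The scalar curvature is
\begin{equation}\label{scal}
\frac{Pf}{f},\qquad\text{where } P=P_h=-2\Delta_h+R_h .
\end{equation}
Let $(h_b,f_b)$ be the pair describing $b$. All metrics on $L$ below equal $h_b+dt^2$ outside a compact set, and paths of them are constant outside a compact set. For such a metric $m$, not necessarily even, put
\[
E_m(\phi)=\int_N\big(2|\nabla\phi|^2+R_m\phi^2\big),\qquad \phi\in C_c^\infty(N\setminus Z).
\]
Call $m$ \emph{coercive} if $E_m(\phi)\geq c\|\phi\|^2_{H^1}$ for some $c>0$. As $R_m$ is bounded, it is enough to have this with the $L^2$-norm. The identity
\begin{equation}\label{ground}
E_h(f\psi)=\int_N\Big(2|\nabla\psi|^2+\frac{Pf}{f}\,\psi^2\Big)f^2
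\end{equation}
shows that $h$ is coercive whenever $(h,f)$ is a psc-metric equal to $b+dt^2$ far out.

\begin{Lemma}\label{connected}
Coercive even metrics exist, and any two are joined by a path of coercive even metrics.
\end{Lemma}

\begin{proof}
\textbf{Compressing $N$.} Let $h_0,h_1$ be even metrics, both cylindrical for $t\geq T$. Put $m_s=(1-s)h_0+sh_1$ and let $N_0$ be the compact part of $N$ cut off by $t=T+1$. By \eqref{ground}, applied to $f_b$, there is $\mu>0$ with $E_{m_s}(\phi)\geq\mu\|\phi\|^2_{L^2}$ for $\phi$ supported in $\{t>T\}$. Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $\{t>T\}$ and $\chi_2$ in $N_0$. The formula
\[
E(\phi)=E(\chi_1\phi)+E(\chi_2\phi)-2\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\phi^2
\]
then gives constants $K,c>0$ such that, for all $s$ and $\phi$,
\[
E_{m_s}(\phi)+K\int_{N_0}\phi^2\geq c\|\phi\|_{H^1}^2 .
\]
By the Sobolev and H\"older inequalities there is $\delta>0$ such that $K\int_{N_0}\phi^2\leq\frac c2\|\phi\|^2_{H^1}$ whenever $N_0\cap\operatorname{supp}\phi$ has volume less than $\delta$.

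Each component of $N_0$ contains a smooth ball of almost full volume. Since the component meets $Z$, we can join the ball to $Z$ by a thin tube. Pushing $Z$ across these tubes and balls gives a compactly supported diffeotopy $\iota_s$ of $L$ with
\[
\iota_0=\mathrm{id},\qquad \iota_s(N)\subset N,\qquad \operatorname{vol}(\iota_1(N)\cap N_0)<\delta .
\]
Hence every $\iota_1^*m_s$ is coercive. If $h_i$ is coercive then so is every $\iota_s^*h_i$, because $\iota_s(N)\subset N$. So coercive metrics exist. Moreover, coercive even metrics $h_0,h_1$ are joined by a path of uniformly coercive metrics, which we again call $m_s$. These need not be even.

\textbf{Restoring evenness.} Fix a bicollar of $Z$ with odd coordinate $r$, positive on $N$ and independent of $t$ far out. Let $V_s$ be the vector field on $Z$ for which $\p_r+V_s$ is $m_s$-orthogonal to $Z$. It has compact support and vanishes if $m_s$ is even. Pull $m_s$ back by the diffeomorphism which moves each level $\{r\}$ along the flow of $V_s$ for time $r\zeta(r)$, where $\zeta$ is a cutoff equal to $1$ near $0$. This preserves $N$ and makes $\p_r$ orthogonal to $Z$. Now $m_s$ and $\sigma^*m_s$ agree at the points of $Z$. On $N$ put
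\[
h_s=m_s+\tfrac12\zeta(r/\epsilon)(\sigma^*m_s-m_s).
\]
Near $Z$ this is the average of $m_s$ and $\sigma^*m_s$, so it extends to a smooth even metric on $L$. If $m_s$ was even, it has not changed.

The difference $h_s-m_s$ is supported where $r=O(\epsilon)$. Its $C^0$, $C^1$ and $C^2$ norms are $O(\epsilon)$, $O(1)$ and $O(\epsilon^{-1})$, so the scalar curvature changes by $O(\epsilon^{-1})$. Since $\phi$ vanishes on $Z$, the integral of $\phi^2$ over this layer is at most $C\epsilon^2\int|\nabla\phi|^2$. Therefore $|E_{h_s}(\phi)-E_{m_s}(\phi)|\leq C\epsilon\|\phi\|^2_{H^1}$, and $h_s$ is coercive for small $\epsilon$. Applied to a single coercive metric, the same procedure proves existence.
\end{proof}

\begin{Lemma}\label{warping}
If $h$ is even and coercive, there is a function $f$, equal to $f_b$ outside a compact set, such that $(h,f)$ is a smooth invariant psc-metric.
\end{Lemma}

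\begin{proof}
\textbf{A supersolution.} Take a positive odd function $f_0$ equal to $f_b$ far out. There $Pf_0/f_0=R_b>0$. So we can choose $\mu>0$ and an even, compactly supported $\eta\geq0$ with $Pf_0+\eta f_0\geq2\mu f_0$ on $N$. By coercivity there is a solution $w\in H^1_0(N)$ of $Pw=\eta f_0$, and testing against the negative part of $w$ shows that $w\geq0$. The odd extension of $w$ solves the same equation on $L$, so it is smooth. As $w\in L^2$, elliptic estimates show that $w$ and its derivatives tend to zero as $t\to\infty$.

Let $\chi_T$ be a cutoff falling from $1$ to $0$ on $T\leq t\leq T+1$, and put $u=f_0+\chi_Tw$. The error $[P,\chi_T]w$ is odd and tends to zero in $C^1$ as $T\to\infty$. For large $T$ its absolute value on $N$ is thus at most $\mu f_0$. Hence $u$ is positive, $u=f_b$ far out, and $Pu\geq\mu f_0$ on $N$.

\textbf{The cone angle.} Choose a constant $c>0$ so small that $a=1-c|du|_h$ is positive on $Z$. Let $r$ now be the signed $h$-distance from $Z$, and extend $a$ constantly along normal geodesics. Let $\zeta(r)$ be an even cutoff supported in a tubular neighbourhood and equal to $1$ for $|r|\leq r_0$. Put
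\[
f_1=cu+a\psi,\qquad \psi=\epsilon\,\zeta(r)\tanh(r/\epsilon).
\]
Then $f_1$ is odd and positive, and $|df_1|_h=1$ on $Z$.

For $0\leq r\leq r_0$ write $x=r/\epsilon$. We have $\langle\nabla a,\nabla r\rangle=0$, and $\Delta r=O(r)$ because $\Delta r$ is odd. Using $x\operatorname{sech}^2x\leq\tanh x$, we obtain
\[
P(a\psi)\geq\big(4a\epsilon^{-1}\operatorname{sech}^2x-C\epsilon\big)\tanh x,
\qquad P(cu)\geq\kappa r=\kappa\epsilon x,
\]
with $C,\kappa>0$ independent of $\epsilon$. If $x\geq2C/\kappa$, the negative term is at most $\kappa r/2$ in size. If $x\leq2C/\kappa$, the bracket is positive once $\epsilon$ is small. So $Pf_1\geq\kappa r/2$ in this region. On the rest of $N$ we have $P(a\psi)=O(\epsilon)$, while $P(cu)$ has a positive lower bound. Thus $(h,f_1)$ is psc for small $\epsilon$.

\textbf{The ends.} Far out, $f_1$ is a function $f_b'$ independent of $t$. Replace it there by $f=(1-\chi)f_b'+\chi f_b$, where $\chi(t)$ rises slowly from $0$ to $1$. The condition on $Z$ is preserved. Also
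\[
Pf=(1-\chi)Pf'_b+\chi Pf_b-2\chi''(f_b-f_b'),
\]
so $Pf/f>0$ if $\chi''$ is small enough.
\end{proof}

\subsection{The proof of Theorem \ref{circle}}
\begin{proof}
Existence follows from the two lemmas. Given two extensions $(h_i,f_i)$, join $h_0$ to $h_1$ by a path $h_s$ as in Lemma \ref{connected}. For each $s$, the set of functions $f$ allowed in Lemma \ref{warping} is non-empty, and it is convex by \eqref{scal}. Suppose $f$ is allowed for $h_s$ and $s'$ is near $s$. Using a fixed bicollar, extend $|df|_{h_{s'}}$ from $Z$ to an even function which is close to $1$, and equal to $1$ outside a compact set. Dividing $f$ by it gives a function allowed for $h_{s'}$, depending continuously on $s'$. A partition of unity on $[0,1]$ now lifts $h_s$ to a path of psc-metrics. Linear interpolation joins the ends of this path to $(h_0,f_0)$ and $(h_1,f_1)$.
\end{proof}

\section{Concordance implies isotopy after taking a product}

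The idea is to place $g_1$ over a domain $A\subset Y$, to place $g_0$ over its complement, and to put the concordance across $\p A$. We then let $A$ grow from $\emptyset$ to $Y$.

\begin{proof}[Proof of Theorem \ref{product}]
\textbf{The class associated to a domain.} Extend the concordance to a psc-metric $\bar g$ on $X\times\R$, equal to $g_1+dt^2$ for $t\leq-\ell$ and to $g_0+dt^2$ for $t\geq\ell$. Let $A\subset Y$ be a compact smooth domain. Choose a bicollar $\p A\times[-1,1]$ whose coordinate $\tau$ is negative inside $A$. Choose a metric $m$ on $Y$ of the form $m_\p+d\tau^2$ on the bicollar. For $\lambda>\ell$, define a metric on $X\times Y$ by
\[
G(A)=\begin{cases}
\bar g+\lambda^2m_\p&\text{over the bicollar, where } t=\lambda\tau,\\
g_1+\lambda^2m&\text{over the rest of } A,\\
g_0+\lambda^2m&\text{over the rest of } Y\setminus A.
\end{cases}
\]
Its scalar curvature is at least $\min R_{\bar g}-C\lambda^{-2}$, with $C$ uniform over compact families of choices. So $G(A)$ is psc for large $\lambda$. Any two bicollars are isotopic, and for a fixed bicollar the possible metrics $m$ form a convex set. Hence the class $\gamma(A)=[G(A)]$ depends only on the isotopy class of $A$.

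The metrics $g_i+\lambda^2g_Y$ are psc for all $\lambda\geq1$, since their scalar curvature is a convex combination of those of $g_i$ and $g_i+g_Y$. Therefore
\[
\gamma(\emptyset)=[g_0+g_Y],\qquad\gamma(Y)=[g_1+g_Y].
\]

\textbf{Crossing a critical point.} Take a Morse function $u$ on $Y$ with distinct critical values. It remains to show that $\gamma(\{u\leq c\})$ does not change as $c$ crosses a critical value $c_0$. Let $D$ be a closed ball about the critical point, in a chart where $u=c_0-|x|^2+|y|^2$. Since $\dim Y\geq3$, one of $x,y$ has at least two coordinates. Let $O(2)$ rotate two such coordinates. This preserves $u|_D$.

Let $\beta$ be a radial bump function, supported in the interior of $D$ and equal to $1$ near the centre. For small $\epsilon>0$ put
\[
A_-=\{u\leq c_0-\epsilon\},\qquad A_+=\{u-2\epsilon\beta\leq c_0-\epsilon\}.
\]
Replacing $\beta$ by $(1-s)\beta+s$ gives an isotopy from $A_+$ to $\{u\leq c_0+\epsilon\}$. The domains $A_\pm$ are invariant in $D$, they agree off the support of $\beta$, and their boundaries are transverse to $\p D$. So we can choose their bicollars and metrics $m_\pm$ to be invariant on $D$, to agree outside a compact subset of the interior of $D$, and to be products in the direction normal to $\p D$.

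For a common large $\lambda$, the metrics $G(A_-)$ and $G(A_+)$ then agree outside $X\times D$. On the rotational manifold $X\times D$ they are invariant psc-metrics with the same boundary. Every component of $X\times D$ meets the axis, so Theorem \ref{circle} gives $\gamma(A_-)=\gamma(A_+)$.
\end{proof}

\section{Gromov-Lawson concordance implies isotopy for every fundamental group}\label{twosidedsec}

\subsection{Two-sided Gromov-Lawson cobordisms}
From now on $\{W;X_0,X_1\}$ is a compact cobordism of dimension $d=n+1\geq6$. Morse functions on $W$ have distinct critical values. They come with gradient-like vector fields which are standard in Morse charts. A critical point of index $k$ has \emph{coindex} $d-k$. We call it \emph{forward} if its coindex is at least $3$, and \emph{backward} if its index is at least $3$. Every critical point is at least one of these.

\begin{Definition}\label{twosided}
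Let $f$ be a Morse function on $W$ and let $\gamma_i\in\pi_0\Riem^+(X_i)$. Write $\gamma_0\sim_f\gamma_1$ if the regular levels of $f$ can be given isotopy classes, beginning with $\gamma_0$ and ending with $\gamma_1$, such that:
\begin{enumerate}
\item[(i)] between critical values, the classes are preserved by the flow;
\item[(ii)] at each critical point, either the point is forward and the surgery map sends the lower class to the upper one, or it is backward and the reverse surgery map sends the upper class to the lower one.
\end{enumerate}
In this case \cite[Theorem 1.2]{W1}, applied to each elementary cobordism in the appropriate direction, gives a psc-metric on $W$ whose ends are any chosen representatives of $\gamma_0$ and $\gamma_1$. We call it a \emph{two-sided Gromov-Lawson cobordism}, or \emph{concordance} if $W=X\times I$.
\end{Definition}

At a point which is both forward and backward, the two alternatives in (ii) are equivalent by (S3). By (S1), the relation $\sim_f$ is unchanged when $f$ and its vector field are deformed through such data. In particular it does not depend on the vector field. If all critical points are forward, $\sim_f$ is the graph of a map, and we recover the cobordisms of \cite{W1}.

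\begin{Lemma}\label{symmetric}
Let $W=(E\times I)\cup T$, glued along $\p E\times I$, and let $f$ be a Morse function which is the projection near $E\times I$. Suppose that:
\begin{enumerate}
\item[(i)] $T$ is rotational, $f|_T$ is invariant, and near $\p E\times I$ the action does not depend on the $I$-coordinate;
\item[(ii)] every critical point is fixed and forward, and $O(2)$ rotates two of its ascending coordinates;
\item[(iii)] every component of the bottom level of $T$ meets the axis.
\end{enumerate}
Let $g_0,g_1$ be psc-metrics on $X_0,X_1$ which agree on $E$, are products near $\p E$, and are invariant on the bottom and top levels of $T$. Then $[g_0]\sim_f[g_1]$.
\end{Lemma}

\begin{proof}
Use a gradient-like field which is invariant on $T$ and equals $\p_t$ near $E\times I$. Suppose that every component of a regular level $T_c$ of $T$ meets the axis. By Theorem \ref{circle}, $g_0|_E$ extends over $T_c$ by an invariant psc-metric, and the resulting class on $f^{-1}(c)$ is unique. The flow preserves these classes.

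The next critical point gives an equivariant embedding $\varphi:S^{k-1}\times D^q\to T_c$, with $q\geq3$. Every component of $S^{k-1}\times S^{q-1}$ contains fixed points. So every component of the complement of the image of $\varphi$ meets the axis. By Theorem \ref{circle}, this complement has an invariant psc-metric with the given boundary metric on $\p E$, and with $ds_{k-1}^2+ds^2_{q-1}$ on the new boundary. Filling in $ds_{k-1}^2+g^q_{tor}$ represents the class on the lower level. Filling in $g^k_{tor}+ds_{q-1}^2$ gives an invariant metric on the upper level of $T$, whose components again all meet the axis. So $S_\varphi$ sends the lower class to the upper class, and induction finishes the proof.
\end{proof}

\subsection{Changing the Morse function}
A Morse function is \emph{ordered} if its critical values increase with the index. We use Cerf's theorem \cite[Chapters III and V]{Ce}, see also \cite[Chapter I]{HW}, in the following form. Any two ordered Morse functions on $W$ are related by deformations through ordered Morse functions and finitely many of these moves:
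\begin{enumerate}
\item[(C1)] two critical points of the same index exchange heights;
\item[(C2)] an elementary birth or death of a pair of critical points of indices $k$ and $k+1$.
\end{enumerate}
An elementary birth is a cut-off version of the family $x_0^3-sx_0-|x|^2+|y|^2$, with $(x,y)\in\R^k\times\R^{n-k}$. It is supported inside a box $D^n\times[a,b]$ on which the old function is the projection, and $[a,b]$ contains no old critical value. The new function is invariant under the action of $O(k)\times O(n-k)$ on $D^n$. The second factor acts on ascending directions at both new critical points.

\begin{Lemma}\label{birth}
An elementary birth does not change the relation $\sim_f$.
\end{Lemma}

\begin{proof}
It suffices to treat the slab $M\times[a,b]$ containing the box, on which the old relation is equality. Suppose $k\leq2$. Since $d\geq6$, both new points are forward, so the new relation is the graph of a map. By Theorem \ref{chernysh}, any class on $M$ contains a metric $g$ which is a torpedo metric on $D^n$. Apply Lemma \ref{symmetric} with $T=D^n\times[a,b]$, $O(2)\subset O(n-k)$ and $g_0=g_1=g$. It shows that the map is the identity. If $k\geq3$, both new points are backward, and the same argument applies to $-f$.
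\end{proof}

Call $f$ \emph{split} if no critical point of index at most $2$ lies above one of index at least $d-2$. Ordered functions are split.

\begin{Theorem}\label{independent}
All split Morse functions on $W$ define the same relation, which we denote $\sim_W$. For every Morse function $f$, if $\gamma_0\sim_f\gamma_1$ then $\gamma_0\sim_W\gamma_1$.
\end{Theorem}

\begin{proof}
Consider two consecutive critical points whose trajectory spheres in the intermediate level are disjoint. Their heights can be exchanged \cite[Theorem 4.1]{Mi}; call the new function $f'$. If both points are forward, or both are backward, then $\sim_f$ and $\sim_{f'}$ coincide by (S2).

Suppose instead that the lower point is only backward and the upper point only forward. Given classes as in Definition \ref{twosided}, let $\gamma$ be the intermediate one. The classes below and above the pair are $S_\varphi\gamma$ and $S_\psi\gamma$, for disjoint embeddings $\varphi,\psi$. We may give the intermediate level of $f'$ the class $S_\psi S_\varphi\gamma=S_\varphi S_\psi\gamma$. So in this case $\sim_f$ implies $\sim_{f'}$.

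When the lower point has the larger index, the spheres are disjoint by general position, and we are in one of the cases above. Sorting the critical points thus gives an ordered function $f'$ such that $\sim_f$ implies $\sim_{f'}$. If $f$ is split, it stays split during the sorting and the last case never occurs, so the two relations coincide. Finally, ordered functions all define the same relation: (C1) is an exchange of the first kind, and (C2) is covered by Lemma \ref{birth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glconc}]
The projection $X\times I\to I$ is split, and its relation is equality. Apply Theorem \ref{independent}.
\end{proof}

\begin{Corollary}\label{compose}
\begin{enumerate}
\item[(a)] The relations $\sim_W$ are compatible with reversing cobordisms and with disjoint unions. If $\gamma_0\sim_W\gamma_1$ and $\gamma_1\sim_{W'}\gamma_2$, then $\gamma_0\sim_{W\cup W'}\gamma_2$.
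\item[(b)] Suppose $W$ has an admissible Morse function, inducing the map $S$. Then $\gamma_0\sim_{W\cup W'}\gamma_2$ if and only if $S\gamma_0\sim_{W'}\gamma_2$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (a), reverse or concatenate Morse functions and apply Theorem \ref{independent}. For (b), an admissible function followed by an ordered one is split.
\end{proof}

\section{Concordance implies isotopy for Gromov-Lawson cobordant metrics}

\subsection{Disk bundles}
Let $\xi$ be a Euclidean vector bundle of rank $q\geq3$ over a closed manifold $B$, with total space of dimension $d$. Let $\gamma_\xi$ be the class on the sphere bundle $S(\xi)$ of connection metrics with small round fibres.

\begin{Lemma}\label{disk}
The disk bundle $D(\xi)$, viewed as a cobordism from $\emptyset$ to $S(\xi)$, has an admissible Morse function $f$ with $\emptyset\sim_f\gamma_\xi$.
\end{Lemma}

\begin{proof}
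For a function $\rho$ on $B$ with regular value $0$, let $\Sigma(\rho)$ be the hypersurface $|v|^2=\rho$ in the total space of $\xi$. It is the union of the sphere bundle over $\{\rho\geq0\}$, with a collar removed, and the disk bundle over $\{\rho=0\}$. Choose a base metric and a connection which are products on the collar. Give the fibres round and torpedo metrics of the same small radius. As in section \ref{connection}, this defines a psc class $\gamma(\rho)$. It is independent of the choices and is preserved by deformations of $\rho$ through functions with regular value $0$.

Let $u:B\to(0,1)$ be a Morse function with distinct critical values. Identify $D(\xi)$ with $\{u+|v|^2\leq1\}$ and put $f=u+|v|^2$. This function is admissible. Its levels are the $\Sigma(c-u)$, and $\gamma(1-u)=\gamma_\xi$.

Let $c$ be a critical value. Take a Morse ball $U\subset B$ about the critical point, and a bump function $\beta$ supported inside $U$ and equal to $1$ near the centre. For small $\epsilon$, set
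\[
\rho_s=c-\epsilon-u+2\epsilon s\beta,\qquad W'=\{(s,v): s\in I,\ v\in\Sigma(\rho_s)\}.
\]
The function $s$ on $W'$ has one critical point, at which the fibre of $\xi$ consists of ascending directions. Replacing $\beta$ by $(1-\tau)\beta+\tau$ deforms $(W',s)$ into $f^{-1}[c-\epsilon,c+\epsilon]$. It therefore suffices to show that $W'$ carries $\gamma(\rho_0)$ to $\gamma(\rho_1)$.

Over the complement of $U$, the cobordism $W'$ is a product. Trivialise $\xi$ near $U$ and take the connection to be trivial there. Choose the base metrics and collars for $\rho_0$ and $\rho_1$ to agree outside $U$, and to be the same product near $\p U$. Let $O(2)\subset O(q)$ act on the part of $W'$ over $U$. Since $q\geq3$, every fibre sphere contains fixed points, and Lemma \ref{symmetric} applies.
\end{proof}

\subsection{Surgery on the cobordism}

\begin{Lemma}\label{interior}
Let $W'$ be obtained from $W$ by surgery on $S^p\times D^q$ in the interior, where $p\geq 0$ and $q\geq3$. If $\gamma_0\sim_W\gamma_1$, then $\gamma_0\sim_{W'}\gamma_1$.
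\end{Lemma}

\begin{proof}
There is a cobordism $W''$ from $X_0\sqcup(S^p\times S^{q-1})$ to $X_1$ such that
\[
W=(X_0\times I\sqcup S^p\times D^q)\cup W'',\qquad
W'=(X_0\times I\sqcup D^{p+1}\times S^{q-1})\cup W''.
\]
All products of round metrics on $S^p\times S^{q-1}$ lie in one class $\pi$. By Lemma \ref{disk} and Corollary \ref{compose}(b), we have $\gamma_0\sqcup\pi\sim_{W''}\gamma_1$. It remains to see that $D^{p+1}\times S^{q-1}$ relates $\emptyset$ to $\pi$. For $p\geq2$ this is Lemma \ref{disk}.

If $p\leq1$, then $q-1\geq4$. Remove from $D^{p+1}\times S^{q-1}$ a small ball about the point $(0,\text{north pole})$. What remains is, $O(q-1)$-equivariantly, the trace of the surgery on $S^p\times\{\text{south pole}\}$. By Lemma \ref{symmetric}, with $E=\emptyset$, it relates $\pi$ to the round class on the boundary of the ball. The ball relates that class to $\emptyset$.
\end{proof}

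\begin{Proposition}\label{bordism}
Let $X$ be simply connected, and let $W$ be a cobordism from $X$ to itself. Suppose that either $W$ is spin and $\widehat W$ is a spin boundary, or $X$ is not spin, $W$ is oriented and $\widehat W$ is an oriented boundary. Then $\gamma_0\sim_W\gamma_1$ implies $\gamma_0=\gamma_1$.
\end{Proposition}

\begin{proof}
There is a spin, respectively oriented, bordism $U$ from $W$ to $X\times I$, relative to the boundary. It has dimension at least $7$. As in \cite{GL}, surgeries in its interior make it simply connected, with $\pi_2(U)=0$ in the spin case and with $w_2:\pi_2(U)\to\mathbb Z/2$ an isomorphism in the other case. In both cases $(U,X\times I)$ is $2$-connected. By handle cancellation \cite{Wa}, $X\times I$ is obtained from $W$ by interior surgeries of codimension at least $3$. Lemma \ref{interior} gives $\gamma_0\sim_{X\times I}\gamma_1$, that is, $\gamma_0=\gamma_1$.
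\end{proof}

\subsection{Neutral manifolds}
Call a closed $d$-manifold $V$ \emph{neutral} if $\emptyset\sim_V\emptyset$.

\begin{Lemma}\label{bundle}
Let $V\to B$ be a bundle whose structure group acts isometrically on a closed connected psc fibre $(F,g_F)$. If $B$ is closed and $\dim B\geq3$, then $V$ is neutral.
\end{Lemma}

\begin{proof}
Take a Morse function on $B$. Over each regular level, give $V$ the class of connection metrics with small fibres. By Corollary \ref{compose}(a), it is enough to relate these classes across one critical point, of index $k$ and coindex $l$. Reversing the direction if necessary, we may assume $l\geq k$, so that $l\geq2$.

The corresponding slab of $B$ is the union of a product and the standard trace $T_0$ from $S^{k-1}\times D^l$ to $D^k\times S^{l-1}$. Trivialise the bundle over $T_0$. We can choose connection metrics $g_0,g_1$ on the two ends which agree off $T=F\times T_0$, and which on the ends of $T$ are
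\[
\delta^2g_F+ds_{k-1}^2+g^l_{tor}\qquad\text{and}\qquad\delta^2g_F+g^k_{tor}+ds^2_{l-1}.
\]
Let $O(2)$ rotate two ascending coordinates of $T_0$. Choose a Morse function on $F$ with distinct critical values and only one local maximum. Multiply it by an invariant bump function around the critical point of $T_0$, and add a small multiple of the result to the function pulled back from $B$. This gives an invariant Morse function. Its critical points are the points $(z,0)$ with $z$ critical in $F$. The coindex of $(z,0)$ is $l$ plus the coindex of $z$. If $l\geq3$, Lemma \ref{symmetric} finishes the argument.

If $l=2$, only the highest critical point $(z,0)$ fails to be forward. It is backward. Its reverse surgery is on the circle $\{(z,0)\}\times S^1$ in $F\times D^k\times S^1$, with a neighbourhood of the form $D^{d-2}\times S^1$. Apply Theorem \ref{chernysh} to $F\times D^k$. Relative to the boundary, it isotopes $\delta^2g_F+g^k_{tor}$ to a metric which is a torpedo metric on $D^{d-2}$. The product with $S^1$ puts $g_1$ into standard form through invariant metrics. The reverse surgery therefore gives a metric on the level just below this critical point which is invariant on $T$ and unchanged elsewhere. Lemma \ref{symmetric} applies to the part of the cobordism below that level.
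\end{proof}

\begin{Lemma}\label{hp}
Every $\HP^2$-bundle $V\to B$ with structure group $PSp(3)$ and closed base is neutral.
\end{Lemma}

\begin{proof}
By Lemma \ref{bundle} we may assume $\dim B\leq2$. Then the bundle has a section, so its structure group reduces to the isotropy group $H=(Sp(2)\times Sp(1))/\pm1$. We now split $V$ as in \cite{Ko,EW}. The space $\HP^2$ is $H$-equivariantly the union of an $8$-disk and a $4$-disk bundle over $\HP^1$. Hence $V=D(\xi_0)\cup D(\xi_1)$, with $\xi_0$ of rank $8$ and $\xi_1$ of rank $4$. The common boundary is an $S^7$-bundle over $B$. By Lemma \ref{disk}, it suffices to show that $\gamma_{\xi_0}=\gamma_{\xi_1}$.

Let $b_t$ be the round metric on $S^7$ with the Hopf fibres scaled by $t\in(0,1]$. It is $H$-invariant, with scalar curvature $48+6t^{-2}-12t^2\geq42$. For a fixed small $\delta$, the connection metrics with fibre $\delta^2b_t$ are therefore psc for all $t\in(0,1]$. At $t=1$ they represent $\gamma_{\xi_0}$. For small $t$ they are connection metrics on $S(\xi_1)$ with small round fibres, so they represent $\gamma_{\xi_1}$.
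\end{proof}

\subsection{The proof of Theorem \ref{cobordant}}
We need two results from bordism theory.
\begin{enumerate}
\item[(B1)] Every class in the kernel of $\alpha:\Omega^{Spin}_d\to KO_d$ contains the total space of an $\HP^2$-bundle with structure group $PSp(3)$. This is due to Stolz \cite{St} at the prime $2$, and to Kreck and Stolz \cite{KS} away from $2$.
\item[(B2)] Every class in $\Omega^{SO}_d$, $d\geq1$, contains the total space of a $\CP^2$-bundle with structure group $PU(3)\rtimes\mathbb Z/2$. This is due to F\"uhring \cite[Theorem 1.1]{Fu}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{cobordant}]
By Theorem \ref{independent}, $[g_0]\sim_W[g_1]$. Suppose that $\widehat W$ is bordant to a neutral manifold $V$, in the oriented sense in case (a) and in the spin sense in case (b). Then $W\sqcup(-V)$ also relates $[g_0]$ to $[g_1]$, and gluing its ends gives a boundary. By Proposition \ref{bordism}, $g_0$ and $g_1$ are isotopic.

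In case (a) such a $V$ always exists. For $d\geq7$, use (B2) and Lemma \ref{bundle}, as the base has dimension $d-4\geq3$. For $d=6$, use $\Omega_6^{SO}=0$.

In case (b), choose a spin structure on $\widehat W$ extending that of $W$. The choice does not affect $\alpha(\widehat W)$: two choices differ in bordism by $X\times S^1$, which has a psc-metric. If $\alpha(\widehat W)=0$, then $V$ exists by (B1) and Lemma \ref{hp}, so the metrics are isotopic. Isotopic metrics are concordant. Finally, gluing a concordance to the psc-metric on $W$ gives a psc-metric on $\widehat W$, which forces $\alpha(\widehat W)=0$ by \cite{Hi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diffeo}]
For (a), apply Theorem \ref{cobordant} to the mapping cylinder of $\phi$.

For (b), let $W$ and $W'$ carry $g$ to $g_1$ and $g_1'$. The reverse of $W$, followed by $W'$, is a two-sided Gromov-Lawson cobordism from $g_1$ to $g_1'$. Its invariant is $\alpha(\widehat{W'})-\alpha(\widehat W)$. By Theorem \ref{cobordant}(b), the map in question is well defined and injective. Every element of $KO_{n+1}$ is $\alpha(V)$ for a closed spin manifold $V$, which surgery makes $2$-connected. Then $W=(X\times I)\#V$ is $2$-connected relative to its upper end, so it has an admissible Morse function \cite{Wa}, and $\alpha(\widehat W)=\alpha(V)$.
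\end{proof}

\end{document}
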